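\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\EE{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\NN{{\mathbb N}}
\newcommand\bD{\mathbf{D}}
\newcommand\HD{\mathbf{HD}}
\newcommand\sR{\mathcal{R}}
\newcommand\sS{\mathcal{S}}
\newcommand\Lip{\mathrm{Lip}}
\newcommand\RG{\mathrm{RG}}
\newcommand\con{\mathrm{con}}

\title[Harmonic functions and excluded minors]{Harmonic Dirichlet Functions and Poisson Boundaries in Graphs with an Excluded Minor}
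\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study harmonic functions on infinite graphs with an excluded minor by means of square-summable metrics.

We show that a transient graph of bounded degree with no infinite clique minor carries infinitely many linearly independent bounded harmonic Dirichlet functions. This extends a theorem of Benjamini and Schramm from planar graphs to every proper minor-closed class. It is enough to exclude the infinite clique as a fat minor.

We then study the Poisson boundary of such a graph. When there are countably many ends, it is the boundary of a square-summable metric, which takes over the role of the circle packing in the planar theory.

Finally, for arbitrary conductances and with no bound on the degrees, we show that a locally finite graph with no infinite clique minor is Liouville if and only if two independent random walks intersect infinitely often.
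\end{abstract}

\maketitle

\section{Introduction}

A function on the vertices of a graph is harmonic if its value at each vertex is the average of its values at the neighbors. A graph is Liouville if all its bounded harmonic functions are constant. Recurrent graphs are Liouville, and so are some transient graphs, such as $\ZZ^3$. We refer to \cite{LP} for background.

Planar graphs are more rigid, as three theorems show. First, Benjamini and Schramm \cite{BS96a,BS96b} proved that a transient planar graph of bounded degree has nonconstant bounded harmonic functions of finite Dirichlet energy; see \cite{CG,Hu} for later developments. Second, under suitable assumptions on the embedding, the Poisson boundary of such a graph is the boundary of its square tiling (Georgakopoulos \cite{Ge}) or of its circle packing (Angel, Barlow, Gurel-Gurevich and Nachmias \cite{ABGN}); see also \cite{HP}. Third, Benjamini, Curien and Georgakopoulos \cite{BCG} proved that a planar graph, whatever its degrees, is Liouville exactly when two independent random walks intersect almost surely.

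The problem we address is whether these theorems need the plane, or only the exclusion of a minor. Several other planar theorems are known to extend to excluded minors, among them the separator theorem \cite{AST}, eigenvalue bounds \cite{BLR}, and the recurrence of distributional limits \cite{BS01,Lee}. For harmonic functions on a fixed transient graph the problem has, to our knowledge, remained open. The planar proofs rest on circle packings, square tilings, duality or the Jordan curve theorem. The closest earlier result is the extension of the first theorem, in \cite{BS96a}, to almost planar graphs: those with a regular map into a planar graph of bounded degree.

One can ask the same question for the fat minors of coarse graph theory \cite{GP}. Excluding a fat minor is a weaker assumption, and it cannot be reduced to the usual one in the way that had been conjectured; see the counterexamples in \cite{AD,DHIM}. We answer the question in both settings, without using any structure theorem.

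Our starting point is the method by which Li \cite{Li}, building on \cite{BS96a}, constructs harmonic Dirichlet functions that vanish on a closed part of the boundary. The radii of a circle packing give a square-summable metric, distances in this metric have finite energy, and the harmonic part of a distance function keeps its boundary values. A second ingredient of \cite{Li}, used there for tail triviality, is that a flow of finite energy has small norm outside a large finite set. We apply these two observations to all square-summable metrics at once. They show that if a single boundary point carries a flow of finite energy, then far out there are random vertices that are close to each other in every such metric. By duality these vertices are joined by random paths that rarely meet, and the paths form an infinite clique minor.

The following theorem collects our results. The terms are defined in Section \ref{s:pre}.

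\begin{theorem}\label{main}
Let $G$ be an infinite, connected, locally finite graph. In (1)--(3), assume that $G$ is transient, has bounded degree, and has no $r$-fat $K_\infty$ minor for some $r\geq0$. The last condition holds whenever $G$ excludes some finite or countable graph as a minor.
\begin{enumerate}
\item There is a square-summable metric $m$ on $G$ such that the random walk converges to a point of the boundary $\partial_mG$, and the law of the limit has no atoms; see Theorem \ref{t:hd}.
\item Each bounded Lipschitz function on $\partial_mG$ is the boundary value of a bounded harmonic Dirichlet function. These functions span a space of infinite dimension. In particular $G$ is not Liouville, and its free and wired uniform spanning forests differ; see Theorem \ref{t:hd} and Corollary \ref{c:eq}.
\item If $G$ has countably many ends, then $\partial_mG$ is its Poisson boundary. In general this holds over each end that the walk reaches with positive probability. If $G$ has no $r$-fat $K_t$ minor for a finite $t$, then the Poisson boundary has at most $t-1$ points over almost every other end; see Theorems \ref{t:pb} and \ref{t:un}.
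\item If $G$ has no $K_\infty$ minor, then for any positive conductances the network is Liouville if and only if two independent random walks a.s.\ have infinitely many vertices in common; see Theorem \ref{t:int}.
\end{enumerate}
\end{theorem}

Thus every transient Liouville graph of bounded degree contains an infinite clique minor, and even arbitrarily fat ones. Parts (1) and (2) also hold for every transient graph of bounded degree with a regular map into such a graph $G$, so they include the almost planar graphs of \cite{BS96a}. Part (4) contains the theorem of \cite{BCG}. Part (3) is the analogue of \cite{ABGN,Ge,HP}, but does not contain those results, which identify the boundary with a specific circle. Example \ref{e:deg} shows that the degree bound is needed in (1) and (2). Example \ref{e:ends} shows that the assumption on ends is needed in (3).

Several tools come from earlier work. The duality between square-summable metrics and the congestion of random paths was applied to finite minor-free graphs by Biswal, Lee and Rao \cite{BLR}. Sampling such paths to build induced or fat minors in finite graphs is done in \cite{KL,BLPP}. Ray graphs, and the moving of tokens on them to find clique minors, are due to Bowler et al.\ \cite{Ub}; see \cite{AH} for families of far-apart rays in the coarse setting. The use of level sets of harmonic functions to identify a Poisson boundary follows \cite{Ge,HP}.

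The remaining sections are arranged as follows.
\begin{itemize}
\item Section \ref{s:pre} gives the definitions and two standard lemmas.
\item Section \ref{s:heavy} builds fat clique minors from a boundary point that carries a flow of finite energy.
\item Section \ref{s:hd} constructs the metric and proves Theorem \ref{main}(1)(2).
\item Section \ref{s:ray} shows that independent random paths to one end are arranged along a path or a cycle, and proves Theorem \ref{main}(4).
\item Section \ref{s:pb} uses this arrangement to prove Theorem \ref{main}(3).
\end{itemize}

\section{Fat Minors, Metrics and Dirichlet Functions}\label{s:pre}

In this section, we fix notation and state the facts about random walks that we use. Throughout, $G=(V,E)$ is an infinite, connected, locally finite simple graph with graph distance $d$. We fix a vertex $o$ and finite sets $o\in V_1\subset V_2\subset\cdots$ with union $V$. Let $E_n$ be the set of edges with both endpoints in $V_n$. Paths are often identified with their vertex sets.

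\subsection{Graph theory}

\begin{definition}\label{d:graph}
Let $r\geq0$ be an integer.
\begin{enumerate}
\item For $A\subset V$, let $N_r(A)=\{x\in V:d(x,A)\leq r\}$.
\item An \emph{escaping path} is a singly infinite path that visits each vertex finitely often. A \emph{tail} of it is obtained by deleting finitely many initial steps.
\item An \emph{end} $\eta$ assigns to each finite $F\subset V$ a component $C(F,\eta)$ of $G\setminus F$, with $C(F',\eta)\subset C(F,\eta)$ when $F\subset F'$. An escaping path \emph{converges} to the unique end $\eta$ such that each $C(F,\eta)$ contains a tail of the path.
\item Let $t\in\NN\cup\{\infty\}$. An \emph{$r$-fat $K_t$ minor} consists of $t$ connected sets $B_i\subset V$ (countably many if $t=\infty$) and, for each pair $\{i,j\}$, a path $P_{ij}$ from $B_i$ to $B_j$, such that
\[
d(B_i,B_j)>r,\qquad d(P_{ij},B_k)>r,\qquad d(P_{ij},P_{i'j'})>r
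\]
whenever $i,j,k$ are distinct and $\{i,j\}\neq\{i',j'\}$.
\item A map between the vertex sets of two graphs is \emph{regular} if it is Lipschitz and its fibers have bounded size.
\end{enumerate}
\end{definition}

\begin{assumption}\label{ap}
The degrees of $G$ are at most $\Delta<\infty$, and $G$ has no $r$-fat $K_\infty$ minor.
\end{assumption}

A $0$-fat $K_\infty$ minor gives an ordinary $K_\infty$ minor: for $i<j$, shorten $P_{ij}$ until its interior avoids $B_i\cup B_j$, and add this interior to $B_i$. Every countable graph is a subgraph of $K_\infty$. Hence a graph of bounded degree that excludes some countable graph as a minor satisfies Assumption \ref{ap} with $r=0$.

\subsection{Metrics and Dirichlet functions}

\begin{definition}
Orient each edge $e$ arbitrarily, from $e^-$ to $e^+$. We write $\|\cdot\|$ for the norm of $\ell^2(E)$ or $\ell^2(V)$.
\begin{enumerate}
\item For $f:V\to\RR$, let $df(e)=f(e^+)-f(e^-)$. We call $f$ a \emph{Dirichlet function} if $\|df\|<\infty$. These functions form a separable Hilbert space $\bD(G)$ with squared norm $f(o)^2+\|df\|^2$, on which evaluation at each vertex is continuous. The harmonic ones form the subspace $\HD(G)$.
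\item An \emph{$L^2$ metric} is a function $m:E\to(0,\infty)$ with $\|m\|<\infty$. Let $d_m$ be the path distance with edge lengths $m$. The \emph{boundary} $\partial_mG$ is the completion of $(V,d_m)$ with $V$ removed.
\item $\Lip(m)$ is the space of functions $f$ such that $|df|\leq Cm$ for some constant $C$. These are the $d_m$-Lipschitz functions. They lie in $\bD(G)$ and extend continuously to $\partial_mG$.
\item A family of escaping paths is \emph{null} if some $L^2$ metric gives each of them infinite length. Following \cite{BS96a}, an $L^2$ metric $m$ is \emph{resolving} if, for each $z\in\partial_mG$, the paths converging to $z$ form a null family.
\end{enumerate}
\end{definition}

The completion is separable, and each vertex is isolated in it. Every function for which $df$ has finite support lies in $\Lip(m)$.

\subsection{Random walks}

Let $X=(X_n)$ be simple random walk, with law $\PP_x$ when started at $x$. Other conductances are used only in Theorem \ref{t:int}.

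\begin{lemma}\label{l:alp}
Let $G$ be transient and $f\in\bD(G)$. Then $f_\infty=\lim_nf(X_n)$ exists a.s., the function $x\mapsto\EE_xf_\infty$ lies in $\HD(G)$, and
\begin{equation}\label{alp}
\EE_o\big(f_\infty-f(o)\big)^2\leq C_0\|df\|^2,
\end{equation}
where $C_0$ does not depend on $f$.
\end{lemma}

\begin{proof}
Take the Royden decomposition $f=g+u$, where $u\in\HD(G)$ and $g$ is a limit in $\bD(G)$ of finitely supported functions. Then $\|df\|^2=\|dg\|^2+\|du\|^2$, and $g(X_n)\to0$ a.s.; see \cite{ALP} or \cite[Chapter 9]{LP}. Let $R$ be the effective resistance from $o$ to infinity. We have $g(o)^2\leq R\|dg\|^2$. The expected number of visits to $x$ under $\PP_o$ is at most $R\deg(x)$, so the martingale $u(X_n)$ has variance at most $2R\|du\|^2$. Hence it converges a.s.\ and in $L^2$, $\EE_of_\infty=u(o)$, and \eqref{alp} holds with $C_0=2R$. The same argument applies at every starting vertex.
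\end{proof}

An event or random variable on path space is \emph{invariant} if it is unchanged when the first step of the path is deleted.

\begin{lemma}\label{l:inv}
For any positive conductances, the formula $u(x)=\EE_xZ$ gives a bijection from bounded invariant random variables $Z$, modulo $\PP_o$-null sets, to bounded harmonic functions $u$. Moreover $u(X_n)\to Z$ a.s.
\end{lemma}

\begin{proof}
See \cite[Chapter 14]{LP}.
\end{proof}

The \emph{Poisson boundary} is the measure space given by the invariant events. If $X_n$ converges to a point $X_\infty\in\partial_mG$, we say that $\partial_mG$ \emph{is} the Poisson boundary when each invariant event agrees a.s.\ with $\{X_\infty\in B\}$ for some Borel set $B$.

If the degrees are at most $\Delta$, then every nonnegative harmonic function satisfies
\begin{equation}\label{harnack}
u(y)\leq\Delta^{d(x,y)}u(x),\qquad x,y\in V.
\end{equation}

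\section{Heavy Points and Infinite Clique Minors}\label{s:heavy}

In this section, we isolate the obstruction to a resolving metric, which we call a heavy point. We show in Proposition \ref{p:heavy} that it forces fat $K_\infty$ minors. The degrees of $G$ are at most $\Delta$ throughout the section.

\begin{definition}
A \emph{heavy point} of $G$ is a continuous linear functional $L$ on $\bD(G)$ such that $L(1)=1$, $L$ vanishes on finitely supported functions, and $L(|f|)=|L(f)|$ for all $f$.
\end{definition}

A heavy point is monotone and commutes with finite minima. It should be viewed as evaluation at a point at infinity.

A \emph{weight} is a nonnegative function $q\in\ell^2(V)$. Let $\delta_q(x,y)$ be the infimum of $\sum_{v\in\gamma}q(v)$ over paths $\gamma$ from $x$ to $y$, endpoints included. Across an edge $uv$, the function $\delta_q(x,\cdot)$ changes by at most $q(u)+q(v)$, and
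\begin{equation}\label{deg}
\sum_{uv\in E}\big(q(u)+q(v)\big)^2\leq2\Delta\|q\|^2.
\end{equation}
So $\delta_q(x,\cdot)\in\bD(G)$. Given a heavy point $L$, define the distance from $x$ to $L$ by
\[
\rho_q(x)=L\big(\delta_q(x,\cdot)\big).
\]
Like $\delta_q$, it is concave and positively homogeneous in $q$. Applying $L$ to the inequality $\delta_q(x,y)\leq\delta_q(x,\cdot)+\delta_q(y,\cdot)$ gives
\begin{equation}\label{tri}
\delta_q(x,y)\leq\rho_q(x)+\rho_q(y).
\end{equation}

\begin{lemma}\label{l:near}
Let $L$ be a heavy point and $\epsilon>0$. There is a finitely supported probability measure $\mu$ on $V$ such that
\begin{equation}\label{near}
\sum_x\mu(x)\rho_q(x)\leq\epsilon\|q\|\qquad\text{for every weight }q.
\end{equation}
\end{lemma}

\begin{proof}
The functional $f\mapsto L(f)-f(o)$ is continuous and vanishes on constants. Hence there is $\theta\in\ell^2(E)$ with
\[
L(f)-f(o)=\langle\theta,df\rangle,\qquad f\in\bD(G).
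\]
In other words, $\theta$ is a unit flow of finite energy from $o$ to $L$. Choose $n$ so that $\sqrt{2\Delta}\,\|\theta\mathbf 1_{E\setminus E_n}\|\leq\epsilon$.

For a weight $q$, let $\psi$ equal $0$ on $V_n$ and $\min_{x\in V_n}\delta_q(x,\cdot)$ off $V_n$. Then $d\psi=0$ on $E_n$, and $|d\psi(uv)|\leq q(u)+q(v)$ on every other edge. Since $L$ commutes with minima and ignores the values on $V_n$, the Cauchy--Schwarz inequality and \eqref{deg} give
\[
\min_{x\in V_n}\rho_q(x)=L(\psi)=\langle\theta,d\psi\rangle\leq\epsilon\|q\|.
\]
Therefore the set
\[
\mathcal C=\{a\in\RR^{V_n}:a\leq\rho_q\text{ on }V_n\text{ for some weight }q\text{ with }\|q\|\leq1\}
\]
is disjoint from the open orthant $(\epsilon,\infty)^{V_n}$. It is convex, because $\rho_q$ is concave in $q$. So there is a nonzero $\mu\in\RR^{V_n}$ with $\langle\mu,a\rangle\leq\langle\mu,a'\rangle$ for all $a\in\mathcal C$ and all $a'$ in the orthant. This forces $\mu\geq0$. After normalizing $\mu$ to have mass one, we get $\langle\mu,a\rangle\leq\epsilon$ on $\mathcal C$, and \eqref{near} follows by homogeneity.
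\end{proof}

The \emph{congestion} of a random path $\gamma$ is $\con(\gamma)=\big(\sum_v\PP(v\in\gamma)^2\big)^{1/2}$. Let $b_r$ be the largest size of a ball of radius $r$. If $\gamma$ and $\gamma'$ are independent, then by the Cauchy--Schwarz inequality
\begin{equation}\label{collide}
\PP\big(d(\gamma,\gamma')\leq r\big)\leq\sum_{d(u,v)\leq r}\PP(u\in\gamma)\PP(v\in\gamma')\leq b_r\,\con(\gamma)\,\con(\gamma').
\end{equation}

\begin{lemma}\label{l:path}
Let $\mu$ and $\mu'$ be given by Lemma \ref{l:near} for the same $L$, with parameters $\epsilon$ and $\epsilon'$. There is a random finite path $\gamma$ whose pair of endpoints has law $\mu\times\mu'$, such that $\con(\gamma)\leq2(\epsilon+\epsilon')$.
\end{lemma}

\begin{proof}
Consider all random finite paths that take finitely many values and whose endpoints have law $\mu\times\mu'$. The vectors $p(v)=\PP(v\in\gamma)$ form a convex set $\mathcal P\subset\ell^2(V)$. Let $q$ be the point of least norm in its closure. Then $q$ is a weight, and $\langle p,q\rangle\geq\|q\|^2$ for all $p\in\mathcal P$. By \eqref{tri} and \eqref{near},
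\[
\|q\|^2\leq\inf_{p\in\mathcal P}\langle p,q\rangle=\sum_{x,y}\mu(x)\mu'(y)\delta_q(x,y)\leq(\epsilon+\epsilon')\|q\|.
\]
Thus $\|q\|\leq\epsilon+\epsilon'$, and any $p\in\mathcal P$ close enough to $q$ gives the required path.
\end{proof}

\begin{proposition}\label{p:heavy}
A graph of bounded degree with a heavy point has an $r$-fat $K_\infty$ minor for every $r$.
\end{proposition}

\begin{proof}
Let $H$ be the graph on $\NN\times\NN$ with a \emph{row edge} from each $(i,j)$ to $(i,j+1)$, and a \emph{cross edge} from $(i,j)$ to $(j,i)$ for each $i<j$. Its degrees are at most $3$, and the cross edges form a matching.

Choose numbers $\epsilon_a>0$, for $a\in\NN\times\NN$, whose sum $\epsilon$ satisfies $36b_r\epsilon^2<1$. Let $\mu_a$ be given by Lemma \ref{l:near} with parameter $\epsilon_a$, and sample independent vertices $x_a$ with laws $\mu_a$. For each edge $aa'$ of $H$, sample a path $\gamma_{aa'}$ from the law in Lemma \ref{l:path} conditioned on having endpoints $x_a,x_{a'}$, using fresh randomness for each edge. The congestions of these paths sum to at most $6\epsilon$.

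Two edges of $H$ with no common endpoint receive independent paths. By \eqref{collide}, the probability that some two such paths come within distance $r$ is at most $b_r(6\epsilon)^2<1$. Fix an outcome in which this does not happen. Let $B_i$ be the union of the paths of the row edges in row $i$, and let $P_{ij}$ be the path of the cross edge from $(i,j)$ to $(j,i)$. Each distance condition in Definition \ref{d:graph}(4) concerns only edges of $H$ with no common endpoint, so all of them hold.
\end{proof}

\begin{corollary}\label{c:noheavy}
Let $G$ have bounded degree and admit a regular map $\Phi$ into a graph $G'$ that satisfies Assumption \ref{ap}. Then $G$ has no heavy point.
\end{corollary}

\begin{proof}
For each edge $uv$ of $G$, choose a geodesic from $\Phi(u)$ to $\Phi(v)$. These geodesics have bounded length, and each edge of $G'$ lies on boundedly many of them. Hence $f\mapsto f\circ\Phi$ is a continuous linear map from $\bD(G')$ to $\bD(G)$. It preserves constants, absolute values and finiteness of support. A heavy point $L$ of $G$ would therefore give a heavy point $f\mapsto L(f\circ\Phi)$ of $G'$, contrary to Proposition \ref{p:heavy}.
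\end{proof}

\section{Harmonic Dirichlet Functions}\label{s:hd}

In this section, we construct the metric that replaces the circle packing, and prove Theorem \ref{main}(1)(2). As in the Kuramochi compactification, the boundary is chosen so that a dense set of Dirichlet functions extends to it continuously.

\begin{theorem}\label{t:hd}
Let $G$ satisfy Assumption \ref{ap}, or more generally the hypotheses of Corollary \ref{c:noheavy}. Then $G$ has a resolving $L^2$ metric $m$. If $G$ is transient, this metric also has the following properties.
\begin{enumerate}
\item The walk $X_n$ converges a.s.\ to a point $X_\infty\in\partial_mG$. The law $\omega$ of $X_\infty$ under $\PP_o$ has no atoms.
\item If $\varphi$ is a bounded Lipschitz function on $\partial_mG$, then $u(x)=\EE_x\varphi(X_\infty)$ is a bounded function in $\HD(G)$, and $u(X_n)\to\varphi(X_\infty)$ a.s.
\item The bounded functions in $\HD(G)$ form a space of infinite dimension.
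\end{enumerate}
\end{theorem}

\begin{proof}
Let $f_1,f_2,\ldots$ be dense in $\bD(G)$, let $m_0$ be any $L^2$ metric, and put
\begin{equation}\label{metric}
m=m_0+\sum_{k\geq1}2^{-k}\frac{|df_k|}{1+\|df_k\|}.
\end{equation}
This is an $L^2$ metric, and $\Lip(m)$ is dense in $\bD(G)$ because it contains every $f_k$.

We claim that for each $z\in\partial_mG$ there are $g_k\in\Lip(m)$ with
\begin{equation}\label{polar}
g_k(z)-g_k(o)=1,\qquad\|dg_k\|\leq2^{-k}.
\end{equation}
Otherwise $g\mapsto g(z)$ is bounded on $\Lip(m)$ in the norm of $\bD(G)$, and it extends to a continuous functional $L$ on $\bD(G)$. Clearly $L(1)=1$, and $L$ vanishes on finitely supported functions. Given $f\in\bD(G)$, take $h_n\in\Lip(m)$ converging to $f$. The functions $|h_n|\in\Lip(m)$ are bounded in $\bD(G)$ and converge pointwise to $|f|$, so they converge to it weakly. Thus $L(|f|)=\lim|h_n(z)|=|L(f)|$. So $L$ is a heavy point, contrary to Corollary \ref{c:noheavy}. This proves the claim.

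A path that starts at $x$ and converges to $z$ has $|dg_k|$-length at least $|g_k(z)-g_k(x)|$, which tends to $1$ as $k\to\infty$. Its length in the $L^2$ metric $m+\sum_k|dg_k|$ is therefore infinite. Hence $m$ is resolving.

Now let $G$ be transient. By Lemma \ref{l:alp}, the limit $a_v=\lim_nd_m(v,X_n)$ exists a.s.\ for every $v$. Applying \eqref{alp} to the function $d_m(\cdot,V_k)$ gives
\[
\EE_o\Big(\min_{v\in V_k}a_v\Big)^2\leq C_0\sum_{e\notin E_k}m(e)^2\longrightarrow0\qquad(k\to\infty).
\]
So $\inf_va_v=0$ a.s., which implies that $(X_n)$ is a Cauchy sequence. By transience its limit lies in $\partial_mG$. By the Markov property, the same holds from every starting vertex. Applying \eqref{alp} to the functions in \eqref{polar} gives $\omega(\{z\})\leq C_04^{-k}$ for all $k$. This proves (1).

For (2), extend $\varphi$ to a Lipschitz function on the completion, and apply Lemma \ref{l:alp} to its restriction to $V$. The convergence of $u(X_n)$ follows from Lemma \ref{l:inv}.

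By (1), the support of $\omega$ is infinite. For any $k$, take $k$ bounded Lipschitz functions with disjoint supports, each positive at some point of the support of $\omega$. They are linearly independent in $L^\infty(\omega)$. By (2), so are the corresponding harmonic functions. This proves (3).
\end{proof}

For a nonempty closed set $\mathcal A\subset\partial_mG$, the choice $\varphi=\min\{1,d_m(\cdot,\mathcal A)\}$ gives a harmonic Dirichlet function whose boundary values vanish exactly on $\mathcal A$. This is the counterpart of \cite[Theorem 1.1(1)]{Li}.

\begin{corollary}\label{c:eq}
For $G$ as in Theorem \ref{t:hd}, the following are equivalent.
\begin{enumerate}
\item $G$ is recurrent.
\item $G$ is Liouville.
\item Every function in $\HD(G)$ is constant.
\item The free and wired uniform spanning forests of $G$ have the same law.
\item The wired uniform spanning forest of $G$ a.s.\ has finitely many trees.
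\end{enumerate}
\end{corollary}

\begin{proof}
It is standard that (1) implies the other statements in every graph; see \cite{BLPS}. Suppose $G$ is transient. Then (2) and (3) fail by Theorem \ref{t:hd}, and (4) is equivalent to (3) by \cite[Theorem 7.3]{BLPS}.

By \cite[Theorem 9.4]{BLPS}, the number of trees in the wired forest is a.s.\ the supremum of those $k$ for which $k$ independent walks, from suitable starting vertices, are pairwise disjoint with positive probability. Any $k$ independent walks from $o$ a.s.\ have distinct limits in $\partial_mG$. So with positive probability they are pairwise disjoint after some fixed time. By the Markov property the supremum is infinite, and (5) fails.
\end{proof}

\begin{example}\label{e:deg}
For each $n\in\NN$, join $n$ to $n+1$ by $2^n$ internally disjoint paths of length two. This graph is planar and transient. Every escaping path visits all large $n$, so each bounded harmonic function has a deterministic limit along the walk, and is constant. Thus the degree bound cannot be dropped from Theorem \ref{t:hd}.
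\end{example}

\section{Ray Graphs and the Intersection Property}\label{s:ray}

In this section, we study how escaping paths to a common end can be linked to each other. Unless there is a fat $K_\infty$ minor, independent random paths are arranged along a path or a cycle; see Lemma \ref{l:cycle}. We deduce Theorem \ref{main}(4). The integer $r\geq0$ is fixed, and the degrees need not be bounded.

\subsection{Ray graphs}

\begin{definition}
\begin{enumerate}
\item A \emph{bundle} is a family of escaping paths that converge to one end, such that $N_r(R)\cap N_r(R')$ is finite for any two members $R,R'$.
\item Let $\sS$ be a finite subfamily of a bundle, and let $N_r(\sS)$ be the $r$-neighborhood of its union. Two members outside $\sS$ are \emph{linked avoiding $\sS$} if, for every finite $F\subset V$, some component of $G\setminus(F\cup N_r(\sS))$ contains tails of both. This is an equivalence relation.
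\item The \emph{ray graph} $\RG(\sR)$ of a finite bundle $\sR$ has vertex set $\sR$. Two members are adjacent if they are linked avoiding all the other members.
\item A \emph{claw} is a bundle of four paths whose ray graph has a vertex of degree three.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:link}
Let $\sR$ be a finite bundle and $\sS\subset\sR$. Two members of $\sR\setminus\sS$ are linked avoiding $\sS$ if and only if they lie in the same component of $\RG(\sR)\setminus\sS$.

In particular $\RG(\sR)$ is connected. For $\sR'\subset\sR$, two members are adjacent in $\RG(\sR')$ if and only if they are joined in $\RG(\sR)$ by a path with no inner vertex in $\sR'$.
\end{lemma}

\begin{proof}
Adjacent members outside $\sS$ are linked avoiding $\sS$, which gives one implication.

For the other, choose a finite set $F$ that contains the pairwise intersections of the sets $N_r(R)$, $R\in\sR$, and is large enough to witness every non-adjacency in $\RG(\sR)$. Let $U(R)$ be the component of $N_r(R)\setminus F$ that contains a tail of $R$. It contains the $r$-neighborhood of a tail, so $N_r(R)\setminus U(R)$ is finite. Let $F'$ be the union of $F$ and these finite sets.

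Suppose $R$ and $R'$ are linked avoiding $\sS$. Take a path from $U(R)$ to $U(R')$ that avoids $F'\cup N_r(\sS)$, and list its visits to the disjoint sets $U(\cdot)$. No member of $\sS$ occurs in the list. Suppose two consecutive visits are to $U(R_1)$ and $U(R_2)$, with $R_1\neq R_2$. These two sets and the segment between the visits form a connected set that avoids $F\cup N_r(\sR\setminus\{R_1,R_2\})$. By the choice of $F$, the members $R_1$ and $R_2$ are adjacent. So the list gives a walk from $R$ to $R'$ in $\RG(\sR)\setminus\sS$.

The last two statements follow by taking $\sS=\emptyset$, and by taking $\sS$ to be $\sR'$ without the two given members.
\end{proof}

A \emph{$t$-spider} is a tree made of three paths of length $t$, its legs, that share only their first vertex.

\begin{lemma}\label{l:finite}
For each $t\geq3$ there is a constant $C(t)$ with the following property. Let $H$ be a finite connected graph that contains no tree with at least $t$ leaves and no $t$-spider. Then some set $Z$ of at most $C(t)$ vertices contains a leaf of every subtree of $H$ with exactly three leaves.
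\end{lemma}

\begin{proof}
All degrees in $H$ are less than $t$. Let $M$ be a maximal set of vertices of degree at least three at mutual distance at least three. Three edges at each vertex of $M$ form a forest, which extends to a spanning tree with at least $|M|$ leaves. Hence $|M|<t$. Let $Z$ be the set of vertices within distance $t+2$ of $M$; its size is bounded in terms of $t$. A subtree with three leaves has its center within distance two of $M$, and has a leg of length less than $t$. The leaf of that leg lies in $Z$.
\end{proof}

\begin{proposition}\label{p:claws}
If a bundle contains infinitely many pairwise disjoint claws, then $G$ has an $r$-fat $K_\infty$ minor.
\end{proposition}

\begin{proof}
We first describe three operations on partial minors. At any moment there are finitely many tokens, which occupy distinct members of the bundle. Token $i$ owns a finite connected set $A_i$, and a tail $T_i$ of its member that starts in $A_i$. For some pairs we have a path $P_{ij}$ from $A_i$ to $A_j$. We maintain the distance conditions of Definition \ref{d:graph}(4) for the sets $A_i\cup T_i$ and the paths built so far. Let $F$ be the $r$-neighborhood of the union of all current $A_i$ and $P_{ij}$. It is finite.
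\begin{itemize}
\item \emph{Adding a token} on an unoccupied member. Give it a tail that avoids $F$ and the $r$-neighborhoods of the occupied members. Its finite set is the first vertex of that tail.
\item \emph{Moving token $i$} to an unoccupied member $R'$. This is allowed if its member and $R'$ are linked avoiding the set $\sS$ of other occupied members. Choose a tail $T'$ of $R'$ and a path $Q$ from $T_i$ to the first vertex of $T'$, both avoiding $F\cup N_r(\sS)$. Add to $A_i$ the path $Q$ and the part of $T_i$ leading to it, and replace $T_i$ by $T'$.
\item \emph{Joining tokens $i$ and $j$.} This is allowed if their members are linked avoiding the set $\sS$ of other occupied members. Let $P_{ij}$ be a path from $T_i$ to $T_j$ that avoids $F\cup N_r(\sS)$. Extend $A_i$ and $A_j$ along their tails to the endpoints of $P_{ij}$.
\end{itemize}
Each operation preserves the distance conditions. Let $\sR$ be any finite subfamily containing the occupied members. By Lemma \ref{l:link}, a token may move along an edge of $\RG(\sR)$ to an unoccupied vertex. Two tokens may be joined if some path between them in $\RG(\sR)$ has no other token.

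We proceed in stages $t=3,4,\ldots$. At stage $t$, add tokens until there are $t$ of them. Choose a finite $\sR$ that contains the occupied members and more than $C(t)$ disjoint claws. By Lemma \ref{l:link}, three members of each claw are the leaves of a subtree of $\RG(\sR)$. By Lemma \ref{l:finite}, $\RG(\sR)$ contains a tree with at least $t$ leaves or a $t$-spider.

Since $\RG(\sR)$ is connected, the tokens can be brought to any prescribed set of $t$ vertices, in some order. Indeed, by shifting the tokens along a path, we can vacate any one occupied vertex and fill any one unoccupied vertex.

If there is a tree with at least $t$ leaves, put the tokens on leaves. Then any two can be joined. If there is a $t$-spider, put the tokens on the first leg, leaving the center free. Suppose $i$ is nearer to the center than $j$. Move the tokens nearer to the center than $j$ out of the first leg in turn, sending $i$ to the second leg and the others to the third. Now $i$ and $j$ can be joined, after which the tokens can be returned to their places. In either case, we join all pairs that have not yet been joined.

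Let $B_i$ be the increasing union of the sets $A_i$ over all stages. The sets $B_i$ and the paths $P_{ij}$ form an $r$-fat $K_\infty$ minor.
\end{proof}

\begin{lemma}\label{l:cycle}
Suppose $G$ has no $r$-fat $K_\infty$ minor. Let $R_1,R_2,\ldots$ be i.i.d.\ random escaping paths that a.s.\ form a bundle. Then a.s.\ the ray graph of every finite subfamily is a path or a cycle.
\end{lemma}

\begin{proof}
Suppose four of the paths form a claw with positive probability. By independence, a.s.\ infinitely many of the quadruples $R_{4k+1},\ldots,R_{4k+4}$ are claws, contrary to Proposition \ref{p:claws}. So a.s.\ there is no claw. By Lemma \ref{l:link}, a vertex of a ray graph together with three of its neighbors would be a claw. Hence each ray graph is connected and has degrees at most two.
\end{proof}

\subsection{The intersection property}

\begin{theorem}\label{t:int}
Let $G$ be locally finite with no $K_\infty$ minor, and give its edges arbitrary positive conductances. The network is Liouville if and only if two independent random walks from $o$ a.s.\ have infinitely many vertices in common.
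\end{theorem}

\begin{proof}
Both statements hold in a recurrent network, so assume transience. Suppose the two walks a.s.\ have infinitely many common vertices. Then a bounded harmonic function has the same limit along both. The two limits are independent, so they are a.s.\ constant, and the function is constant by Lemma \ref{l:inv}.

Conversely, suppose the network is Liouville, so that invariant events have probability $0$ or $1$. Consider an event concerning finitely many independent walks that is invariant in each walk separately. Integrating over one walk at a time shows that it also has probability $0$ or $1$.

In particular, the walk converges to a deterministic end. If the intersection statement fails, then two independent walks a.s.\ have finitely many common vertices. So independent walks a.s.\ form a bundle, with $r=0$. Take four of them. Each of the six possible edges of their ray graph defines an event that is invariant in each walk. By symmetry, these events all have probability $0$ or all have probability $1$. Since the ray graph is connected, it is a.s.\ complete. This contradicts Lemma \ref{l:cycle}.
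\end{proof}

\section{The Poisson Boundary}\label{s:pb}

In this section, we prove Theorem \ref{main}(3). Throughout, $G$ is transient and satisfies Assumption \ref{ap}, and $m$ is the metric \eqref{metric}. Let $\eta(X)$ be the end to which the walk converges. We call an end $\eta$ \emph{charged} if $\PP_o(\eta(X)=\eta)>0$. For a charged end, Lemma \ref{l:cycle} provides an angular coordinate. We show that $X_\infty$ determines this coordinate, and that the coordinate determines a given invariant event. Uncharged ends are treated by a counting argument.

\subsection{Charged ends}

Fix a charged end $\eta$, and let $\nu$ be $\PP_o$ conditioned on $\eta(X)=\eta$. Since $m(e)\to0$ at infinity, every sequence of distinct vertices of $N_r(X)$ converges to $X_\infty$. By Theorem \ref{t:hd}(1), independent samples from $\nu$ a.s.\ have distinct limits. They therefore form a bundle.

\begin{lemma}\label{l:wall}
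For $\nu$-a.e.\ path $Y_0$ there is a measurable function $\pi$ on paths, uniformly distributed on $[0,1]$ under $\nu$, with the following property. For $\nu$-a.e.\ $Y$ there is a finite set $F_Y$ such that, if a connected set $C$ is disjoint from
\[
W_Y=F_Y\cup N_r(Y_0\cup Y),
\]
then at least one of the events
\[
\{X\text{ has a tail in }C,\ \pi(X)<\pi(Y)\},\qquad\{X\text{ has a tail in }C,\ \pi(X)>\pi(Y)\}
\]
has $\nu$-measure zero.
\end{lemma}

\begin{proof}
Let $R_1,R_2,\ldots$ be i.i.d.\ with law $\nu$. By Lemma \ref{l:cycle} and Fubini's theorem, for a.e.\ $Y_0$ we can fix $Y_1,Y_2$ so that a.s.\ $Y_0,Y_1,Y_2,R_1,R_2,\ldots$ is a bundle whose finite ray graphs are all paths or cycles.

Take a finite subfamily containing $Y_0,Y_1,Y_2$. If its ray graph is a path, close it to a cycle by adding an edge. Read the cycle from $Y_0$, in the direction that reaches $Y_1$ before $Y_2$. By Lemma \ref{l:link}, deleting one of the $R_i$ does not change the order of the remaining members. We thus obtain a linear order $\prec$ on the $R_i$, and whether $R_i\prec R_j$ is a measurable function of these two paths. Define
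\[
\pi(R)=\nu\{S:S\prec R\}.
\]
The $n$-th moment of $\pi$ is the probability that $R_{n+1}$ is the largest of $R_1,\ldots,R_{n+1}$, which is $1/(n+1)$. Hence $\pi$ is uniform. By transitivity, $R_1\prec R_2$ a.s.\ implies $\pi(R_1)\leq\pi(R_2)$. Ties have probability zero, so $\prec$ a.s.\ agrees with the order given by $\pi$.

By Lemma \ref{l:link} and Fubini's theorem, a.e.\ $Y$ has the following two properties.
\begin{enumerate}
\item For a.e.\ pair $S,S'$ with $\pi(S)<\pi(Y)<\pi(S')$, the paths $S,S'$ are not linked avoiding $\{Y_0,Y\}$.
\item Among a.e.\ four paths, some two are linked avoiding $\{Y_0,Y\}$. This holds because deleting two vertices from a path or a cycle leaves at most three components.
\end{enumerate}
Fix such a $Y$. Partition the paths according to the component of $G\setminus(V_n\cup N_r(Y_0\cup Y))$ in which they have a tail. This is a countable partition of a set of full measure, and it gets finer as $n$ grows. By (2), at most three parts have positive measure. So, modulo null sets, the partition is constant from some $n_0$ on. Then a.e.\ two paths in the same part at level $n_0$ are linked avoiding $\{Y_0,Y\}$. By (1), no part has positive measure on both sides of $\pi(Y)$. Take $F_Y=V_{n_0}$.
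\end{proof}

\begin{theorem}\label{t:pb}
Let $\eta$ be a charged end and $A$ an invariant event. Then $A\cap\{\eta(X)=\eta\}$ agrees a.s.\ with $\{X_\infty\in B\}$ for some Borel set $B\subset\partial_mG$.

Consequently, if $G$ has countably many ends, then $\partial_mG$ is its Poisson boundary. In that case every bounded harmonic function is a pointwise limit of uniformly bounded functions in $\HD(G)$.
\end{theorem}

\begin{proof}
The indicator of each set $C(V_n,\eta)$ lies in $\Lip(m)$, so $X_\infty$ determines whether $\eta(X)=\eta$. It remains to show that $X_\infty$ determines $A$ under $\nu$. We may assume $\nu(A)<1$.

Let $u(x)=\PP_x(A)$, so that $u(X_n)\to\mathbf 1_A$ a.s. Choose a path $Y_0$ as in Lemma \ref{l:wall} that converges in $d_m$ and along which $u$ tends to $0$. Let $\pi$ be the corresponding function.

\emph{Step 1: $X_\infty$ determines $\pi(X)$.} Take $Y$ as in Lemma \ref{l:wall}, convergent in $d_m$. Let $z\in\partial_mG$ differ from the limits of $Y$ and $Y_0$. These limits are the only accumulation points of $W_Y$, so $d_m(z,W_Y)=3s$ for some $s>0$. Any two vertices in the open ball $O_z$ of radius $s$ about $z$ are joined by a path of length less than $2s$, and such a path avoids $W_Y$. So the vertices of $O_z$ lie in one component of $G\setminus W_Y$.

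By Lemma \ref{l:wall}, the indicator of $\{\pi(X)<\pi(Y)\}$ is $\nu$-a.s.\ constant on $\{X_\infty\in O_z\}$. Countably many such balls cover all but two points of $\partial_mG$, and $X_\infty$ has no atoms. Hence $X_\infty$ determines the event $\{\pi(X)<\pi(Y)\}$ up to a null set. The admissible values of $\pi(Y)$ are dense in $[0,1]$, so $X_\infty$ determines $\pi(X)$.

\emph{Step 2: $\pi(X)$ determines $A$.} For each $n$, consider the components $C$ of $\{u>1/2\}\setminus V_n$ in which $X$ has a tail with positive $\nu$-probability. Let $J_C$ be the open interval between the essential infimum and the essential supremum of $\pi(X)$ on that event. Let $I_n$ be the union of these intervals.

Almost every path in $A$ has a tail in one of these countably many components. Since $\pi$ has no atoms, $\pi(X)\in I_n$ a.s.\ on $A$, for every $n$.

For a.e.\ $Y\notin A$, the function $u$ tends to $0$ along both $Y$ and $Y_0$. By \eqref{harnack}, the set $W_Y\cap\{u>1/2\}$ is finite. For large $n$, all the components $C$ are therefore disjoint from $W_Y$, and Lemma \ref{l:wall} gives $\pi(Y)\notin I_n$. We conclude that $A=\{\pi(X)\in\bigcap_nI_n\}$ up to a $\nu$-null set. With Step 1, this proves the first statement.

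If there are countably many ends, then $\eta(X)$ is a.s.\ charged. Taking the union over charged ends shows that $\partial_mG$ is the Poisson boundary. By Lemma \ref{l:inv}, each bounded harmonic function then has the form $x\mapsto\EE_x\varphi(X_\infty)$ with $\varphi$ bounded and Borel. Approximate $\varphi$ $\omega$-a.e.\ by uniformly bounded Lipschitz functions. The law of $X_\infty$ under $\PP_x$ is absolutely continuous with respect to $\omega$, so Theorem \ref{t:hd}(2) and dominated convergence finish the proof.
\end{proof}

\subsection{Uncharged ends}

The next theorem says that the Poisson boundary has at most $t-1$ points over almost every uncharged end. Its proof is in the spirit of Moore's theorem on triods in the plane.

\begin{theorem}\label{t:un}
Suppose $G$ has no $r$-fat $K_t$ minor, where $2\leq t<\infty$. Let $A_1,\ldots,A_t$ be disjoint invariant events. Then
\[
\min_{1\leq i\leq t}\PP_o\big(A_i\mid\eta(X)\big)=0
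\]
a.s.\ on the event that $\eta(X)$ is not charged.
\end{theorem}

\begin{proof}
Let $u_i(x)=\PP_x(A_i)$ and $U_i=\{x:1-u_i(x)<\Delta^{-r}/2\}$. By \eqref{harnack}, we have $u_i>1/2$ on $N_r(U_i)$. Since $\sum_iu_i\leq1$, the sets $U_i$ are at mutual distance greater than $r$. On $A_i$, the walk a.s.\ has a tail in a component of $U_i$. The ends reached by escaping paths within a given component form a closed set, by K\"onig's lemma.

Suppose the conclusion fails. Then there is a set of uncharged ends, of positive probability, each of which is reached by an escaping path in every $U_i$. Such a set is uncountable, while each $U_i$ has countably many components. So there are components $C_i$ of $U_i$, for $1\leq i\leq t$, and infinitely many ends that are reached within every $C_i$.

Choose distinct such ends $\eta_{ij}=\eta_{ji}$, one for each pair $\{i,j\}$. For each $i$, choose escaping paths $R_{ij}\subset C_i$, for $j\neq i$, that start at a common vertex and converge to $\eta_{ij}$. Let $B_i=\bigcup_jR_{ij}$. Choose a finite set $F$ for which the components $D_{ij}=C(F,\eta_{ij})$ are distinct. Then choose a finite set $F'\supset F$ with $R_{ij}\setminus F'\subset D_{ij}$ for all $i\neq j$.

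Join $R_{ij}$ to $R_{ji}$ by a path $P_{ij}$ in $C(N_r(F'),\eta_{ij})$. The set $N_r(P_{ij})$ is connected and avoids $F'$, so it lies in $D_{ij}\setminus F'$. It therefore misses the other paths $P_{i'j'}$, and each $B_k$ with $k\notin\{i,j\}$. We have built an $r$-fat $K_t$ minor, a contradiction.
\end{proof}

\begin{example}\label{e:ends}
We construct a transient graph of bounded degree with no $K_5$ minor for which no $L^2$ metric gives the Poisson boundary.

Let $T$ be the binary tree of finite words in $0$ and $1$. For $k\geq1$, let $S_k$ be the set of words of length $k^2+2k$ that end with $k$ zeros. Form $G$ from two copies of $T$ by joining the two copies of each vertex in $\bigcup_kS_k$. This graph has degrees at most four and tree-width at most three, so it has no $K_5$ minor. Let $\sigma$ be the automorphism that exchanges the copies.

The projection of the walk to $T$ is a delayed simple random walk. Its expected number of visits to $S_k$ is $O(2^{-k})$. So the walk eventually stays in one copy. Let $A$ be the invariant event that this is the first copy. Then a.s.\ exactly one of $X$ and $\sigma X$ lies in $A$.

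Let $m$ be any $L^2$ metric, and let $v$ be a vertex at level $k^2$. Descend from $v$ to a uniformly chosen one of its $2^k$ descendants in $S_k$, cross to the other copy, and ascend to $\sigma v$. This random path $\gamma$ satisfies
\[
\sum_e\PP(e\in\gamma)^2=2\sum_{j=1}^k2^{-j}+(2k+1)2^{-k}\leq4.
\]
By the Cauchy--Schwarz inequality, $d_m(v,\sigma v)$ is at most twice the norm of $m$ on the edges beyond level $k^2$. This bound tends to $0$ as $k\to\infty$. The walk visits every large level, so $X$ and $\sigma X$ have the same limit in $\partial_mG$. Hence $X_\infty$ does not determine $A$.
\end{example}

\end{document}
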